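\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\title[Hearing spherical obstacles]{Hearing spherical obstacles and where they are placed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a domain of $\R^3$ bounded by two spheres of radii $R_0<R_1$, concentric or not, is determined by its Neumann spectrum among all bounded smooth open sets, provided that $R_0/R_1\le 1/11$ or $R_0/R_1\ge 1999/2000$. For every $N$, the same is true of a nonempty open set of balls with $N$ spherical obstacles. No symmetry, analyticity or topology is prescribed for the competing domain.

For arbitrary radii, we show that a domain bounded by two spheres is determined by either its Dirichlet or its Neumann spectrum among doubly connected domains of $\R^3$, and by the two spectra together among all smooth domains of $\R^n$, $n\ge3$.
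\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{s1}

Let $\Omega\subset\R^n$ be a \emph{smooth domain}, by which we mean a bounded open set, not necessarily connected, with $C^\infty$ boundary. The \emph{Neumann} problem
\begin{equation}\label{neumann}
\left\{
\begin{array}{rclll}
\Delta u&=&-\mu\,u&\text{in}&\Omega\\
\partial u/\partial\nu&=&0&\text{on}&\partial\Omega,
\end{array}
\right.
\end{equation}
where $\nu$ is the outward unit normal, has a sequence of eigenvalues
$$0=\mu_1(\Omega)\le\mu_2(\Omega)\le\cdots\to\infty,$$
counted with multiplicity. The Dirichlet eigenvalues will be written $\lambda_j(\Omega)$. We say that $\Omega$ is \emph{determined} by a spectrum if every smooth domain with that spectrum is congruent to $\Omega$.

The question of which domains are so determined was made famous by Kac \cite{Ka}. Balls are, because the spectrum gives the volume and the boundary area. Gordon, Webb and Wolpert \cite{GWW} found noncongruent isospectral polygons. In the plane, positive answers have been obtained for certain ovals by Watanabe \cite{Wa} and for ellipses of small eccentricity by Hezari and Zelditch \cite{HZ2}. In higher dimensions, the latter authors \cite{HZ1} recover generic analytic domains with the symmetries of an ellipsoid, but only within that class. We know of no published example of a connected domain of $\R^3$, other than a ball, which is determined by its Dirichlet or Neumann spectrum among all smooth domains.

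Balls with a spherical obstacle are natural candidates. For $0<R_0<R_1$ and $|C|<R_1-R_0$, put
$$\Omega(C)=B(O,R_1)\setminus\bar B(C,R_0).$$
Hersch \cite{He}, Harrell, Kr\"oger and Kurata \cite{HKK} and Kesavan \cite{Ke} showed that $\lambda_1(\Omega(C))$ is largest for $C=O$, and the last two papers prove that it decreases strictly with $|C|$. El Soufi and Kiwan \cite{EK} proved that $C=O$ is also the unique maximizer of $\lambda_2(\Omega(C))$. Thus the spectrum locates the obstacle, once the domain is known to be bounded by two spheres of given radii. Our purpose is to dispense with this prior knowledge.

\begin{theorem}\label{main}
Let $n=3$ and assume that
$$\frac{R_0}{R_1}\le\frac1{11}\qquad\text{or}\qquad\frac{R_0}{R_1}\ge\frac{1999}{2000}.$$
Then, for every position $C$ of the obstacle, $\Omega(C)$ is determined by its Neumann spectrum among all smooth domains of $\R^3$.
\end{theorem}

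The difficulty is that the heat trace in dimension three does not directly give the topology of the boundary. Its constant term mixes the Euler characteristic with the Willmore energy. From this term we obtain an alternative (Lemma \ref{alt}): an isospectral domain is either bounded by two round spheres, or bounded by a single surface whose Willmore energy falls short of $8\pi$ by a definite amount. Two geometric inequalities (Lemmas \ref{par} and \ref{chord}) show that such a surface cannot have the volume, area and total mean curvature of $\Omega(C)$. The position of the obstacle is then read from the first singularity of the wave trace (Lemma \ref{pos}).

We have not been able to exclude a connected boundary for the intermediate values of $R_0/R_1$, nor to prove Theorem \ref{main} for the Dirichlet spectrum alone. For arbitrary radii we have the following result, in which \emph{doubly connected} means connected with exactly two boundary components.

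\begin{theorem}\label{all}
Let $R_0$, $R_1$ and $C$ be arbitrary.
\begin{itemize}
\item[(i)] Among doubly connected smooth domains of $\R^3$, $\Omega(C)$ is determined by its Dirichlet spectrum, and also by its Neumann spectrum.
\item[(ii)] Among all smooth domains of $\R^n$, $n\ge3$, $\Omega(C)$ is determined by its Dirichlet and Neumann spectra together.
\end{itemize}
\end{theorem}

The method is not limited to one obstacle. A \emph{ball with $N$ obstacles} is a domain
$$B(O,R)\setminus\bigcup_{i=1}^N\bar B(c_i,r_i),$$
where the closed balls $\bar B(c_i,r_i)$ are disjoint and contained in $B(O,R)$. For $n=3$, the admissible parameters $(R,r_i,c_i)$ form an open subset $\mathcal P_N$ of $\R^{4N+1}$.

\begin{theorem}\label{many}
Let $n=3$ and $N\ge1$.
\begin{itemize}
\item[(i)] Let $\Omega$ be a ball of radius $R$ with $N$ obstacles of the same radius $r\le R/(11N)$, in any position. Every smooth domain with the Neumann spectrum of $\Omega$ is, up to translation, a ball of radius $R$ with $N$ obstacles of radius $r$.
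\item[(ii)] There is a nonempty open subset of $\mathcal P_N$ all of whose members are determined by their Neumann spectrum among all smooth domains. For $N\ge3$ they can be taken to have no nontrivial symmetry.
\end{itemize}
\end{theorem}

The closest earlier results concern the Steklov problem. Polterovich and Sher \cite{PoS} used a heat invariant containing the Willmore energy to recognize the ball among domains of $\R^3$ with connected boundary. Wang and Yun \cite{WY} treat balls and concentric shells in dimension three, and Jin and Wang \cite{JW} treat concentric annuli in the plane. For the Laplacian in $\R^3$, the study of the constant term of the heat trace goes back to Waechter \cite{Wae}.

\section{Counting the obstacles and proofs of Theorems \ref{main} and \ref{all}}\label{s2}

Let $\Omega\subset\R^n$ be a smooth domain and $\Sigma=\partial\Omega$. The principal curvatures $\kappa_j$ of $\Sigma$ are signed so as to be positive when $\Omega$ is a ball. Set $h=\sum\kappa_j$ and $|A|^2=\sum\kappa_j^2$. As $t\to0$, the Neumann and Dirichlet heat traces are equal to (see \cite{BG})
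\begin{equation}\label{heat}
\frac1{(4\pi t)^{n/2}}\left(|\Omega|\pm\frac{\sqrt{\pi t}}2\,|\Sigma|+\frac t3\int_\Sigma h\,d\sigma+\frac{\sqrt\pi\,t^{3/2}}{192}\,I_\pm+O(t^2)\right),
\end{equation}
where $+$ corresponds to the Neumann condition, $-$ to the Dirichlet condition, and
$$I_+=\int_\Sigma(13h^2+2|A|^2)\,d\sigma,\qquad I_-=\int_\Sigma(10|A|^2-7h^2)\,d\sigma .$$

For $n=3$ we write $H=h/2$, $dm=d\sigma/4\pi$ and
$$U=\frac{3|\Omega|}{4\pi},\qquad S=\int_\Sigma dm,\qquad M=\int_\Sigma H\,dm,\qquad W=\int_\Sigma H^2\,dm .$$
Let $\chi$ be the Euler characteristic of $\Sigma$. Since $|A|^2=4H^2-2\kappa_1\kappa_2$, the Gauss--Bonnet formula gives $I_+=8\pi(30W-\chi)$ and $I_-=8\pi(6W-5\chi)$. Hence each spectrum determines $U$, $S$ and $M$. In addition, the Neumann spectrum determines $30W-\chi$ and the Dirichlet spectrum determines $6W-5\chi$. A ball with $N$ obstacles has $W=N+1$, $\chi=2(N+1)$ and
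\begin{equation}\label{values}
U=R^3-\sum r_i^3,\qquad S=R^2+\sum r_i^2,\qquad M=R-\sum r_i .
\end{equation}
Quantities attached to a second domain $\Omega'$ will carry a prime, and we do not distinguish a domain from its translates.

\begin{lemma}\label{alt}
Let $\Omega\subset\R^3$ be a ball with $N$ obstacles, and let $\Omega'$ be a smooth domain with $b+1$ boundary components.
\begin{itemize}
\item[(i)] If $\Omega'$ has the Neumann spectrum of $\Omega$, then either $\Omega'$ is a ball with $N$ obstacles, or $b<N$ and $W'\le N+1-\frac1{15}$.
\item[(ii)] If $\Omega'$ is connected and has the Dirichlet spectrum of $\Omega$, then either $\Omega'$ is a ball with $N$ obstacles, or $b>N$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i) the eigenvalue $0$ is simple, so $\Omega'$ is connected in both cases. Let $p$ be the sum of the genera of the components of $\partial\Omega'$, so that $\chi'=2(b+1-p)$. By Willmore's inequality \cite{Wi}, each component contributes at least $1$ to $W'$, and exactly $1$ only if it is a round sphere. Therefore $W'\ge b+1$, and equality forces $\Omega'$ to be a ball with $b$ obstacles.

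In case (i), the relation $30W'-\chi'=28(N+1)$ reads
$$15\,(W'-b-1)=14(N-b)-p .$$
Thus $b\le N$, and $b=N$ implies $W'=b+1$. If $b<N$, the same relation gives
$$W'=N+1-\frac{N-b+p}{15}\le N+1-\frac1{15}.$$
In case (ii), the relation $6W'-5\chi'=-4(N+1)$ reads
$$3\,(W'-b-1)=2(b-N)-5p .$$
Thus $b\ge N$, and $b=N$ implies $W'=b+1$.
\end{proof}

For small obstacles, we rule out the second possibility in (i) by the classical device of outer parallel surfaces.

\begin{lemma}\label{par}
Every smooth domain of $\R^3$ satisfies, for all $t>0$,
$$S+2tM+t^2W\ge\big(U^{1/3}+t\big)^2 .$$
\end{lemma}

\begin{proof}
Let $E$ be the set of points at distance at most $t$ from $\bar\Omega$. A point of $\partial E$ has the form $y+t\nu(y)$, where $y\in\Sigma$ is a nearest point of $\bar\Omega$. Since $y$ minimizes the distance, $1+t\kappa_j(y)\ge0$ for $j=1,2$. At such a point the Jacobian of $y\mapsto y+t\nu(y)$ is $(1+t\kappa_1)(1+t\kappa_2)\le(1+tH)^2$. By the area formula,
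$$\frac{\mathcal H^2(\partial E)}{4\pi}\le\int_\Sigma(1+tH)^2dm=S+2tM+t^2W .$$
The left side is at least $(3|E|/4\pi)^{2/3}$ by the isoperimetric inequality, and $(3|E|/4\pi)^{1/3}\ge U^{1/3}+t$ by the Brunn--Minkowski inequality.
\end{proof}

\begin{proposition}\label{small}
Let $0<Nr\le1/11$. Let $\Omega\subset\R^3$ be a ball with $N$ obstacles, with radii $\rho=(R,r_1,\dots,r_N)$, and set $\rho_0=(1,r,\dots,r)$. If $\rho$ is close enough to $\rho_0$, every smooth domain $\Omega'$ with the Neumann spectrum of $\Omega$ is a ball with $N$ obstacles. Its radii $\rho'$ equal $\rho_0$ if $\rho=\rho_0$, and tend to $\rho_0$ as $\rho\to\rho_0$. These statements are uniform in $\Omega'$ and in the positions of the obstacles.
\end{proposition}

\begin{proof}
We claim that, for $\rho=\rho_0$,
\begin{equation}\label{strict}
S+2rM+r^2\Big(N+1-\frac1{15}\Big)<\big(U^{1/3}+r\big)^2 .
\end{equation}
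By (\ref{values}), the left side is $(1+r)^2-r^2/15$. Put $u=U^{1/3}=(1-Nr^3)^{1/3}$. Since $u\ge u^2\ge u^3\ge1-11^{-3}$, we have
$$(1+r)^2-(u+r)^2=Nr^3\,\frac{1+u+2r}{1+u+u^2}\le\frac{r^2}{11}\cdot\frac{24/11}{3-2\cdot11^{-3}}=\frac{264}{3991}\,r^2<\frac{r^2}{15}.$$
This proves (\ref{strict}). Both sides of (\ref{strict}) are continuous functions of $\rho$ alone, so it remains true near $\rho_0$. As $\Omega'$ has the same $U$, $S$, $M$ as $\Omega$, Lemma \ref{par} gives $W'>N+1-\frac1{15}$. By Lemma \ref{alt}, $\Omega'$ is a ball with $N$ obstacles.

Now let $R',r_1',\dots,r_N'\ge0$ be any numbers for which the three expressions (\ref{values}) take the same values as at $\rho_0$. Set $x_0=R'+r$ and $x_i=r-r_i'$. Then
\begin{align*}
\sum_{i=0}^Nx_i^2&=S+2rM+(N+1)r^2=(1+r)^2,\\
\sum_{i=0}^Nx_i^3&=U+3rS+3r^2M+(N+1)r^3=(1+r)^3 .
\end{align*}
Hence $\sum x_i^2(1+r-x_i)=0$, and every term of this sum is nonnegative. As $x_0>0$, we get $x_0=1+r$, and then $x_i=0$ for $i\ge1$. This settles the case $\rho=\rho_0$. When $\rho\to\rho_0$, the radii $\rho'$ stay bounded because $S'=S$, and the argument just given shows that $\rho_0$ is their only limit point.
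\end{proof}

For thin shells we need a lower bound on the volume enclosed by a surface with $W<2$. For surfaces of genus zero, such a bound follows, without an explicit constant, from the work of Schygulla \cite{Sc}. The proof below combines the monotonicity identity of Simon \cite{Si} (see also Li and Yau \cite{LY}) with a signed count of chords. Formulas of the latter kind are classical in integral geometry, see \cite{Po} and, for the kernel used here, \cite{St,Bu}.

\begin{lemma}\label{chord}
Every smooth domain of $\R^3$ satisfies, for all $L>0$,
$$S-\frac{4U}{3L}\le\left(\sqrt{(W-1)S}+\frac{WL}{\sqrt6}\right)^2 .$$
\end{lemma}

\begin{proof}
For distinct $x,y\in\Sigma$, put $\ell=|y-x|$ and
$$k(y,x)=\frac{2\,(y-x)\cdot\nu(y)}{\ell^2}.$$
This function is bounded, since $\Sigma$ is smooth and compact. Let $\varphi(s)=(1-|s|/L)_+$. We estimate from both sides the integral
$$J=\iint_{\Sigma\times\Sigma}k(y,x)\,k(x,y)\,\varphi(\ell)\,dm(x)\,dm(y).$$

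\emph{Lower bound.} Describe an oriented line by its direction $\omega\in\Sp^2$ and its intersection $z$ with $\omega^\perp$, and use the measure $dz\,d\omega$. Almost every line meets $\Sigma$ transversally, at points with arclength parameters $s_1<\dots<s_{2e}$, where it alternately enters and leaves $\Omega$. Let $f$ be the indicator function of $\Omega$ along the line. Then
\begin{equation}\label{crofton}
\begin{aligned}
\iint e\,dz\,d\omega&=\frac12\int_{\Sp^2}\int_\Sigma|\omega\cdot\nu|\,d\sigma\,d\omega=4\pi^2S,\\
\iint\Big(\int_\R f\Big)dz\,d\omega&=4\pi|\Omega|=\frac{16\pi^2}3\,U .
\end{aligned}
\end{equation}
The map which sends $(x,y)$ to the line from $x$ to $y$ has Jacobian $|\omega\cdot\nu(x)|\,|\omega\cdot\nu(y)|/\ell^2$. Indeed, $y\mapsto\omega$ has Jacobian $|\omega\cdot\nu(y)|/\ell^2$ for fixed $x$, and $x\mapsto z$ has Jacobian $|\omega\cdot\nu(x)|$ for fixed $\omega$. Since $k(y,x)k(x,y)=-4(\omega\cdot\nu(x))(\omega\cdot\nu(y))/\ell^2$, the area formula yields
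$$J=-\frac1{4\pi^2}\iint\sum_{i<j}(-1)^{i+j}\varphi(s_j-s_i)\,dz\,d\omega .$$
Now $L\,\varphi(s-s')$ is the measure of the set of $u$ for which $(u,u+L)$ contains both $s$ and $s'$. Therefore
\begin{align*}
2e+2\sum_{i<j}(-1)^{i+j}\varphi(s_j-s_i)&=\frac1L\int_\R\Big(\sum_{u<s_i<u+L}(-1)^i\Big)^2du\\
&=\frac1L\int_\R\big(f(u)-f(u+L)\big)^2du\le\frac2L\int_\R f .
\end{align*}
With (\ref{crofton}), this gives $J\ge S-4U/(3L)$.

\emph{Upper bound.} We use the formula $\int_\Sigma\operatorname{div}_\Sigma X\,d\sigma=\int_\Sigma2H\,X\cdot\nu\,d\sigma$. Fix $x\in\Sigma$ and $a>0$. The field $X(y)=(y-x)/(a^2+\ell^2)$ satisfies
$$\operatorname{div}_\Sigma X=\frac{2a^2}{(a^2+\ell^2)^2}+2(X\cdot\nu)^2,$$
whence
\begin{equation}\label{simon}
\int_\Sigma\frac{4a^2}{(a^2+\ell^2)^2}\,dm(y)+\int_\Sigma(H-2X\cdot\nu)^2\,dm(y)=W .
\end{equation}
As $a\to0$, the first integral tends to $1$, and $2X\cdot\nu$ tends boundedly to $k(y,x)$. Thus
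\begin{equation}\label{ly}
\int_\Sigma\big(k(y,x)-H(y)\big)^2dm(y)=W-1 .
\end{equation}
For $0\le u\le1$ we have $u(1-u)\le\frac14$ and $u^3(1-u)\le\frac{27}{256}$, so that
$$(1-u)\Big(1+\frac32u^2\Big)^2=1-u\Big(1-3u(1-u)-\frac94u^3(1-u)\Big)\le1 .$$
This means that $\varphi(\ell)\le a^4/(a^2+\ell^2)^2$ when $a^2=2L^2/3$. By (\ref{simon}),
\begin{equation}\label{area}
\int_\Sigma\varphi(\ell)\,dm(y)\le\frac{WL^2}6\qquad\text{for all }x\in\Sigma .
\end{equation}
By symmetry and the inequality $2\alpha\beta\le\alpha^2+\beta^2$, we have $J\le\iint k(y,x)^2\varphi(\ell)\,dm\,dm$. Write $k(y,x)=(k(y,x)-H(y))+H(y)$ and apply the triangle inequality in $L^2(\varphi\,dm\,dm)$. The first summand has squared norm at most $(W-1)S$ by (\ref{ly}). The second has squared norm at most $W^2L^2/6$ by (\ref{area}), with the roles of $x$ and $y$ exchanged. The lemma follows.
\end{proof}

\begin{proposition}\label{thin}
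Let $n=3$ and $R_0/R_1\ge1999/2000$. Every smooth domain with the Neumann spectrum of $\Omega(C)$ is a ball with one obstacle.
\end{proposition}

\begin{proof}
Set $v=U/S^{3/2}$, which is the same for both domains. For $\Omega(C)$ we have
$$U=(R_1-R_0)(R_1^2+R_1R_0+R_0^2)\le\tfrac32(R_1-R_0)S$$
and $\sqrt S\ge1.41\,R_1$. Hence $v<5.32\cdot10^{-4}$.

If the conclusion failed, Lemma \ref{alt} would give $W'\le29/15$. Lemma \ref{chord} with $L=\sqrt S/50$ would then yield
$$1-\frac{200}3\,v\le\left(\sqrt{\frac{14}{15}}+\frac{29}{750\sqrt6}\right)^2<0.9642,$$
that is, $v>5.37\cdot10^{-4}$. This is a contradiction.
\end{proof}

It remains to locate the obstacle. Let $\Omega\subset\R^n$ be a ball with obstacles, and let $w(t)=\sum_j\cos(t\sqrt{\mu_j})$ be its Neumann wave trace. What follows applies equally to the Dirichlet wave trace.

The boundary is strictly convex along the outer sphere and strictly concave along the obstacles. The closed generalized billiard trajectories, which we call \emph{orbits}, are therefore of two kinds. Some glide along a great circle of the outer sphere. The others are closed polygons, reflected transversally at their vertices, whose sides may be tangent to obstacles. An orbit with no vertex on an obstacle is an orbit of the ball $B(O,R)$, and so has length at least $4R$.

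A \emph{gap} is the shortest segment joining two non-concentric boundary spheres. If it has length $g$ and the two spheres have curvatures $k_1,k_2$, counted here as $1/r_i$ for an obstacle and $-1/R$ for the outer sphere, we define $q$ by
\begin{equation}\label{q}
1+gq=(1+gk_1)(1+gk_2).
\end{equation}
Explicitly, $q=|c_i-c_j|/(r_ir_j)$ for a gap between two obstacles, and $q=|c_i|/(r_iR)$ for a gap ending on the outer sphere. In particular $q>0$.

A gap which meets no third sphere, traversed back and forth, is an orbit of length $2g$. Its linear Poincar\'e map $P$ is the direct sum of $n-1$ copies of
$$\begin{pmatrix}1&0\\2k_1&1\end{pmatrix}\begin{pmatrix}1&g\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2k_2&1\end{pmatrix}\begin{pmatrix}1&g\\0&1\end{pmatrix}.$$
This matrix has trace $2+4gq$, so $|\det(I-P)|=(4gq)^{n-1}\neq0$. Each such orbit has two reflections and is a nondegenerate minimum of the length, so they all have the same Maslov factor. We shall use the following two known facts (see also the book \cite{PeS}).

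\smallskip
\emph{The Poisson relation} \cite{AM,MS}. On $(0,\infty)$, $w$ is smooth away from the lengths of orbits.

\smallskip
\emph{The trace formula} \cite{GM}, in the case of gaps. Let $T$ be isolated in the set of lengths of orbits, and assume that each orbit of length $T$ is a gap, meeting no third sphere, traversed once back and forth. Then near $T$, modulo an integrable function,
\begin{equation}\label{trace}
w(t)=\alpha_n\sum_{\text{gaps with }2g=T}\frac{2g}{(4gq)^{(n-1)/2}}\ \delta(t-T),
\end{equation}
where $\alpha_n\ne0$ is a universal constant.

\begin{lemma}\label{pos}
Fix $R_0<R_1$. If $\Omega(C)$ and $\Omega(C')$ have the same Neumann spectrum, or the same Dirichlet spectrum, then $|C|=|C'|$.
\end{lemma}

\begin{proof}
Let $g=R_1-R_0-|C|$ be the distance between the two boundary spheres of $\Omega(C)$. If an orbit has a vertex on the obstacle, the two sides at that vertex end on the outer sphere. Hence all orbits have length at least $2g$, and $w$ is smooth on $(0,2g)$.

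Let $C\neq O$. An orbit of length close to $2g$ has exactly one vertex on the obstacle, and the two sides at that vertex are close to the gap. They meet the outer sphere almost normally, so a further side would have length close to $2R_1$. There is thus no further side. The orbit is a common normal of the two spheres, and hence it is the gap. By (\ref{trace}), $w$ is singular at $2g$.

If $|C|>|C'|$, the wave trace of $\Omega(C)$ is therefore singular at a point where that of $\Omega(C')$ is smooth.
\end{proof}

For the Dirichlet spectrum, Lemma \ref{pos} also follows from \cite{HKK,Ke}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega'$ have the Neumann spectrum of $\Omega(C)$. By Proposition \ref{small}, applied after scaling with $N=1$, or by Proposition \ref{thin}, $\Omega'$ is a ball with one obstacle. Its radii are $R_1$ and $R_0$, since they are determined by $M=R_1-R_0$ and $S=R_1^2+R_0^2$. By Lemma \ref{pos}, $\Omega'$ is congruent to $\Omega(C)$.
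\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
(i) By Lemma \ref{alt} with $b=N=1$, the competing domain is a ball with one obstacle. We conclude as above.

(ii) Let $\Omega'$ have both spectra of $\Omega(C)$. It is connected. The numbers $I_+$ and $I_-$ determine $\int h^2$ and $\int|A|^2$ separately. Hence the nonnegative function $|A|^2-h^2/(n-1)$ has integral zero on $\partial\Omega'$. All components of $\partial\Omega'$ are thus totally umbilical, and $\Omega'$ is a ball of radius $R'$ with obstacles of radii $r'_1,\dots,r'_b$, where $b\ge0$.

For $F(\kappa)=\kappa^{-1},1,\kappa,\kappa^2$, the quantity
$$\Lambda(F)=R'^{\,n-1}F(1/R')+\sum_ir_i'^{\,n-1}F(-1/r'_i)$$
is a fixed multiple of $|\Omega'|$, $|\partial\Omega'|$, $\int h$, $\int h^2$, respectively. On the span of these four functions, $\Lambda$ therefore takes the same values as for $\Omega(C)$. The function
$$F(\kappa)=\Big(\kappa+\frac1{R_0}\Big)^2\Big(1-\frac1{R_1\kappa}\Big)$$
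has $\Lambda(F)=0$ and is nonnegative for $\kappa<0$. Thus $F(1/R')\le0$, which means $R'\ge R_1$. The function $F(\kappa)=(\kappa+1/R_0)^2$ gives
$$R'^{\,n-3}\Big(1+\frac{R'}{R_0}\Big)^2+\sum_ir_i'^{\,n-1}\Big(\frac1{R_0}-\frac1{r_i'}\Big)^2=R_1^{n-3}\Big(1+\frac{R_1}{R_0}\Big)^2 .$$
It follows that $R'=R_1$ and that $r_i'=R_0$ for all $i$. Equality of the boundary areas gives $b=1$, and Lemma \ref{pos} ends the proof.
\end{proof}

\begin{remark}
Whatever the radii, the proof of Lemma \ref{alt} shows that a smooth domain of $\R^3$ with the Neumann spectrum of $\Omega(C)$, but not congruent to it, would be bounded by a single surface of some genus $p$, with $W=(29-p)/15$. To remove the restriction in Theorem \ref{main}, it would suffice to show that no closed embedded surface with $W\le29/15$ has $(U,S,M)=(R_1^3-R_0^3,\,R_1^2+R_0^2,\,R_1-R_0)$. We leave this question open.
\end{remark}

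\section{Balls with several obstacles}\label{s3}

Part (i) of Theorem \ref{many} is contained in Proposition \ref{small}, and part (ii) for $N=1$ follows from Theorem \ref{main}. Let now $N\ge2$. We shall place the obstacles so close to one another, and to the outer sphere, that the whole configuration can be rebuilt from its narrow gaps.

We start from a configuration with exact contacts. On the sphere of radius $1-r$ centered at $O$, choose $p_1,p_2,p_3$ at mutual distance $2r$. For $i\ge4$, let $p_i$ be the mirror image of $p_{i-3}$ in the plane through $O$, $p_{i-2}$, $p_{i-1}$. Then
$$|p_i|=1-r,\qquad|p_i-p_j|=2r\quad\text{for }1\le|i-j|\le2 .$$
As $r\to0$, the points $p_1,\dots,p_N$, magnified by $1/(2r)$, converge up to rigid motions to the vertices of a straight planar strip of unit equilateral triangles. In that strip, vertices with $|i-j|\ge3$ are at distance at least $\sqrt3$. We can therefore fix $r\le1/(11N)$ so small that $|p_i-p_j|>3r$ for $|i-j|\ge3$. Any three consecutive $p_i$ are linearly independent.

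From now on we only consider balls with $N$ obstacles whose radii differ by at most $r/2$ from the corresponding entries of $\rho_0=(1,r,\dots,r)$.

\begin{lemma}\label{short}
There is $\tau>0$ such that, in every such domain, a gap of length at most $\tau$ meets no third sphere, and every orbit of length at most $\tau$ is a gap traversed back and forth one or more times.
\end{lemma}

\begin{proof}
For small $\tau$, a set of diameter at most $\tau$ meets at most two boundary spheres. Otherwise, passing to a limit, we would find three regions with disjoint interiors, each a ball or the exterior of a ball, with a common boundary point. Their inner normals at that point would be pairwise opposite, which is impossible. We also take $\tau<1/4$.

An orbit of length at most $\tau$ has a vertex on an obstacle, and the next vertex lies on another sphere. So its vertices lie on exactly two spheres. Let $d(x)$ be the distance from $x$ to the line through their centers. It is enough to show that $d=0$ on the orbit. Suppose that this is not so.

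We use the following observation. At a vertex, the velocity jumps by a positive multiple of the inward normal $\eta=-\nu$. Suppose that a function $G$, smooth near that vertex, attains there its maximum over the orbit. Its derivative along the orbit is nonnegative on arrival and nonpositive on departure. Hence $\partial G/\partial\eta\le0$, and in case of equality both derivatives vanish.

Assume first that both spheres bound obstacles. The convex function $d$ attains its positive maximum over the orbit at a vertex. There $\partial d/\partial\eta=d/r_i>0$, which contradicts the observation.

Assume now that the spheres are the outer one and $\partial B(c,r_i)$. Then $|c|\ge R-r_i-\tau$, and on the orbit
$$x\cdot c/|c|\ge|c|-r_i-\tau\ge R-2r_i-2\tau>0 .$$
So there is $\beta>0$ such that the convex function $G(x)=d(x)-\beta\,x\cdot c$ has maximum $0$ over the orbit. This maximum is attained at a vertex $x$, where $d(x)>0$. Since $G$ is homogeneous of degree one, $\nabla G(x)\cdot x=0$. If $x$ were on the obstacle, we would have
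$$r_i\,\frac{\partial G}{\partial\eta}=\nabla G(x)\cdot(x-c)=\beta|c|^2>0 .$$
Thus $x$ is on the outer sphere, and $\partial G/\partial\eta=0$ there. By the observation, $G$ has derivative zero at $x$ along the next side. Being convex and nonpositive on that side, it vanishes on the whole of it. The next vertex is then also a maximum point. By induction all vertices lie on the outer sphere, a contradiction.
\end{proof}

We call a gap \emph{outer} if it ends on the outer sphere, and \emph{inner} otherwise. For $n=3$, the weight of a gap in (\ref{trace}) is $1/(2q)$.

\begin{proposition}\label{gaps}
There is $\varepsilon>0$ with the following property. Let $\Omega$ be a ball with $N$ obstacles whose radii are within $\varepsilon$ of $\rho_0$, and let $0<\gamma<\varepsilon$. Assume that all gaps of $\Omega$ are longer than $\gamma$, and that those shorter than $2\gamma$ have distinct lengths. Let $\Omega'$ be a smooth domain with the Neumann spectrum of $\Omega$. Then $\Omega'$ is a ball with $N$ obstacles, and to each gap of $\Omega$ shorter than $2\gamma$ there corresponds a gap of $\Omega'$ of the same type, with the same $g$ and the same $q$.
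\end{proposition}

\begin{proof}
By Proposition \ref{small}, $\Omega'$ is a ball with $N$ obstacles when $\varepsilon$ is small, and its radii tend to $\rho_0$ as $\varepsilon\to0$. We may thus assume that Lemma \ref{short} applies to both domains and that $4\varepsilon<\tau$.

The common wave trace is smooth on $(0,2\gamma]$, because $\Omega$ has no orbit that short. If the shortest gap of $\Omega'$ had length $g'\le\gamma$, the trace would be singular at $2g'$, since all the weights in (\ref{trace}) are positive. Hence all gaps of $\Omega'$ are longer than $\gamma$. In both domains, an orbit shorter than $4\gamma$ is therefore a gap traversed only once back and forth.

Consider a gap of $\Omega$ with parameters $g<2\gamma$ and $q$. Comparing the singularities at $2g$, we obtain
\begin{equation}\label{match}
\frac1q=\sum\frac1{q'},
\end{equation}
where the sum runs over the gaps of $\Omega'$ of length $g$. As $\varepsilon\to0$, the numbers $1/q$ and $1/q'$ tend uniformly to $r/2$ for inner gaps and to $r/(1-r)$ for outer gaps, by (\ref{q}). Since
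$$2\cdot\frac r2<\frac r{1-r}<3\cdot\frac r2,$$
neither of these two limits is a sum of two or more numbers chosen from among them. For small $\varepsilon$, the sum (\ref{match}) therefore has exactly one term, which comes from a gap of the same type, and $q'=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Only (ii) with $N\ge2$ remains to be proved. Let $g_i=R-r_i-|c_i|$ and $g_{ij}=|c_i-c_j|-r_i-r_j$ be the lengths of the gaps. Call $\{i,j\}$ an \emph{edge} if $1\le|i-j|\le2$. Take $\varepsilon<r/2$ as in Proposition \ref{gaps}. For $0<\gamma<\varepsilon$, let $\mathcal U_\gamma\subset\mathcal P_N$ be defined by the following conditions.
\begin{itemize}
\item[(a)] The radii are at distance less than $\varepsilon$ from $\rho_0$, and the $r_i$ are distinct.
\item[(b)] The numbers $g_i$, together with the numbers $g_{ij}$ for edges $\{i,j\}$, are distinct and lie in $(\gamma,2\gamma)$. The other $g_{ij}$ exceed $2\gamma$.
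\item[(c)] For every edge $\{i,j\}$ and every pair $\{k,l\}\ne\{i,j\}$,
$$\Big(1+\frac{g_{ij}}{r_k}\Big)\Big(1+\frac{g_{ij}}{r_l}\Big)\neq\Big(1+\frac{g_{ij}}{r_i}\Big)\Big(1+\frac{g_{ij}}{r_j}\Big).$$
\item[(d)] Any three consecutive centers are linearly independent. For $i\ge4$, the mirror image of $c_i$ in the plane through $O$, $c_{i-2}$, $c_{i-1}$ is at distance less than $r/2$ from $c_{i-3}$.
\end{itemize}

These conditions are open. Let us check that $\mathcal U_\gamma$ is nonempty for some $\gamma$. Take $R=1$, and choose distinct $r_i$ very close to $r$ such that the sums $1/r_i+1/r_j$, $i<j$, are distinct. Then take $\gamma$ very small and prescribe distinct values in $(\gamma,2\gamma)$ for the $g_i$ and for the $g_{ij}$ on edges. Condition (c) holds once $\gamma$ is small enough.

We have now prescribed the numbers $|c_i|$, and the numbers $|c_i-c_j|$ on edges, as close as we like to $|p_i|$ and $|p_i-p_j|$. They are realized by points $c_i$ close to $p_i$. This is clear for $c_1$ and $c_2$. Each further $c_i$ is obtained by intersecting three spheres centered at $O$, $c_{i-2}$, $c_{i-1}$, and this intersection is transversal because $p_{i-2},p_{i-1},p_i$ are linearly independent. Conditions (b) and (d) then follow from the properties of the $p_i$.

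Let $\Omega\in\mathcal U_\gamma$, and let $\Omega'$ be a smooth domain with the same Neumann spectrum. We apply Proposition \ref{gaps}. The $N$ outer gaps of $\Omega$ have distinct lengths, so they correspond to the outer gaps of $N$ distinct obstacles of $\Omega'$. Number these obstacles accordingly. Then $g_i'=g_i$ and, by (\ref{q}),
$$\Big(1+\frac{g_i}{r_i'}\Big)\Big(1-\frac{g_i}{R'}\Big)=\Big(1+\frac{g_i}{r_i}\Big)\Big(1-\frac{g_i}R\Big),\qquad1\le i\le N .$$
If $R'>R$, this gives $r_i'>r_i$ for all $i$, contrary to $S'=S$. The case $R'<R$ is excluded in the same way. Hence $R'=R$, $r_i'=r_i$ and $|c_i'|=|c_i|$.

The gap of $\Omega$ along an edge $\{i,j\}$ corresponds to an inner gap of $\Omega'$, between obstacles $k$ and $l$, with the same $g$ and $q$. By (\ref{q}) and (c), $\{k,l\}=\{i,j\}$. Thus $|c_i'-c_j'|=|c_i-c_j|$ on every edge.

The first three centers (the first two if $N=2$) have the same Gram matrix in both domains. After an orthogonal transformation we may assume that they coincide. Let $i\ge4$ and suppose that $c_j'=c_j$ for $j<i$. The points $c_i'$ and $c_i$ have the same distances to $O$, $c_{i-2}$ and $c_{i-1}$. So $c_i'$ is either $c_i$ or its mirror image in the plane through these three points. In the second case (d) gives $|c_i'-c_{i-3}'|<r/2$, and two obstacles of $\Omega'$ would overlap. Hence $c_i'=c_i$ for all $i$, and $\Omega'=\Omega$.

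Finally, an isometry of $\Omega$ fixes $O$, and it fixes each $c_i$ because the radii are distinct. For $N\ge3$ it is the identity, by (d).
\end{proof}

\end{document}
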